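\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{cond}{Condition}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\title{Extreme Eigenvalues of Sparse Random Graphs\\ with Fixed Edge Count or Fixed Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit laws of the largest nontrivial adjacency eigenvalues of sparse random graphs in which (1) the number of edges is fixed, or (2) every degree is fixed. When edges are independent, Tracy--Widom fluctuations are known to give way to Gaussian ones as the average degree falls below $N^{1/3}$. We prove that this transition occurs at $N^{1/6}$ for the uniform graph $G(N,m)$, and at $N^{1/9}$ for the uniform graph with a prescribed degree sequence that is typical for an Erd\H{o}s--R\'enyi graph. The Gaussian variances are explicit, and for $G(N,m)$ we also obtain the law in the critical window. The main step shows that the Tracy--Widom component of the spectrum is asymptotically independent of the entire degree sequence. As an application, we determine the sharp threshold for the adjacency matrix rescaled by its observed average degree.
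\end{abstract}

\tableofcontents

\section{Introduction}

An observed network is commonly compared with a random graph that shares some of its features, such as its number of edges or its degrees. The largest nontrivial eigenvalues are natural statistics for this comparison, since they measure expansion and reveal communities (see e.g.\ \cite{BS}). Their limit theory, however, has been developed mainly for graphs with independent edges and for regular graphs. We ask what becomes of it when a sparse irregular graph is subject to exact constraints.

We consider three simple random graphs on $N$ vertices with average degree about $d$.

\smallskip
\noindent $\bullet$ In $G(N,p)$, each pair of vertices is an edge independently with probability $p$.

\noindent $\bullet$ In $G(N,m)$, the original model of Erd\H{o}s and R\'enyi \cite{ER}, the edges are $m$ pairs sampled without replacement.

\noindent $\bullet$ The graph $G(\delta)$ is uniform among graphs with degree sequence $\delta=(\delta_1,\dots,\delta_N)$. We take $\delta$ to be typical for $G(N,p)$.
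\smallskip

The first model is well understood when $d$ grows polynomially. The second eigenvalue obeys the GOE Tracy--Widom law for $d\ge N^{2/3+\varepsilon}$ by \cite{EKYY2}, and for $d\ge N^{1/3+\varepsilon}$ by \cite{LS}. Huang, Landon and Yau \cite{HLY} found a transition to Gaussian fluctuations at $d\asymp N^{1/3}$, and He and Knowles \cite{HK} extended the Gaussian regime to $d\ge N^\varepsilon$. Lee \cite{Lee} constructed a random location around which the extreme eigenvalues are optimally rigid. Huang and Yau \cite{HY} proved that the fluctuations around it are Tracy--Widom, and \cite{HHW} carried this over from the centered matrix to the adjacency matrix. Regular graphs have no Gaussian regime \cite{BHKY,HMY}. For independent edges with prescribed \emph{expected} degrees, bulk statistics were studied in \cite{AC}. To our knowledge, the limit law has not been determined for sparse $G(N,m)$, or for sparse graphs with a prescribed degree sequence of Erd\H{o}s--R\'enyi type.

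Both models are $G(N,p)$ conditioned on an event, but these events have vanishing probability, so a weak limit theorem for $G(N,p)$ says nothing about them. For $G(\delta)$ the probability is exponentially small, and even the known rigidity bounds do not transfer to an individual sequence. Moreover, the answer has to change, because the Gaussian term of \cite{HLY,HK} is a function of the number of edges. Monotonicity arguments, which transfer many central limit theorems to $G(N,m)$ \cite{J07}, do not resolve scales smaller than this term.

Our main results are the last two rows of the following table. The third column is the standard deviation of the Gaussian part of $\lambda_2/\sqrt d$. The transition occurs where it equals the Tracy--Widom scale $N^{-2/3}$.
\begin{center}
\begin{tabular}{llll}
Model & Source of Gaussian fluctuation & Size & Transition\\\hline
$G(N,p)$ \cite{HLY,HK} & number of edges & $\sqrt2\,d^{-1/2}N^{-1/2}$ & $N^{1/3}$\\
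$G(N,m)$ & variance of the degrees & $2\sqrt2\,d^{-1}N^{-1/2}$ & $N^{1/6}$\\
$G(\delta)$ & correlation of adjacent degrees & $3\sqrt2\,d^{-3/2}N^{-1/2}$ & $N^{1/9}$
\end{tabular}
\end{center}

A further contribution concerns $G(N,p)$ itself. Dividing its adjacency matrix by the square root of the observed average degree removes the leading Gaussian term. The result is Tracy--Widom for $d\ge N^{2/9+\varepsilon}$ \cite{HLY}, and for smaller $d$ the remaining fluctuations were bounded in \cite{HK}. We find their law, and show that the Tracy--Widom limit holds precisely when $d/N^{1/6}\to\infty$.

Section \ref{sec:2} fixes notation and states the results for independent entries that we use. Section \ref{sec:3} explains the method and presents the limit theorems. Section \ref{sec:4} treats the rescaled matrix, and Section \ref{sec:5} describes what remains open. The proofs are in the appendices.

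\section{Random Graphs and the Random Spectral Edge}
\label{sec:2}

\subsection{Graphs}
We write $\PP$ and $\E$ for probability and expectation in $G(N,p)$, and set
\[
d=Np,\qquad q=\sqrt{d(1-p)},\qquad M=\tbinom N2 .
\]
For $G(N,m)$ we always take $p=m/M$. The following is assumed throughout.

\begin{cond}\label{cond}
For some fixed $\varepsilon>0$, $N^\varepsilon\le d\le N^{2/3-\varepsilon}$.
\end{cond}

A graph $G$ has adjacency matrix $A$, edge count $e(G)$ and degree sequence $D=(D_1,\dots,D_N)$. The set $N[i]$ consists of $i$ and its neighbors. With $\one$ the all-ones vector and $J=\one\one^T$, let
\[
H=(h_{ij})=\frac{A-p(J-I)}{q},\qquad x=H\one,\qquad\text{so that}\quad x_i=\frac{D_i-(N-1)p}{q}.
\]
Eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ are listed in decreasing order. We study
\[
\mu_a=\lambda_{a+1}(A)/q,\qquad a=1,\dots,r,
\]
for fixed $r$. We write $\tau_1>\tau_2>\cdots$ for the joint limit of $N^{2/3}(\lambda_a-2)$ in the GOE. Thus $\tau_1$ has the Tracy--Widom law.

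An event has \emph{overwhelming probability} if its complement has probability $O(N^{-C})$ for every $C$. We write $U\prec V$, or $U=O_\prec(V)$, if for each $c>0$ the inequality $|U|\le N^cV$ holds with overwhelming probability. Such bounds survive conditioning on an event of probability at least $N^{-C}$. They also pass to moments when $|U|\le N^C$ surely and $V\ge N^{-C}$ is deterministic. We use both facts without comment.

\subsection{Tree Statistics}
For a forest $\mathcal T$ with $\nu$ components and no isolated vertices, define the centered count
\[
Y_{\mathcal T}=N^{-\nu}\sum\nolimits^*\prod_{e\in E(\mathcal T)}h_e ,
\]
where $\sum^*$ runs over injective labelings of the vertices by $\{1,\dots,N\}$. These are the building blocks of Janson's orthogonal decomposition \cite{J94}. We write $Y_1,Y_2,Y_3$ for the paths with one, two and three edges, and $Y_\star$ for the star with three edges. For $i\ne j$,
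\begin{equation}\label{eq:square}
h_{ij}^2=N^{-1}+g\,h_{ij},\qquad g=(1-2p)/q .
\end{equation}
Consequently
\begin{equation}\label{eq:Y12}
Y_1=\frac1N\sum_i x_i,\qquad Y_2=\frac1N\sum_i x_i^2-\frac{N-1}{N}-gY_1 .
\end{equation}
Hence $Y_1$ is a function of $e(G)$ and vanishes in $G(N,m)$. Both $Y_2$ and $Y_\star$ are functions of $D$. The statistic $Y_3$ measures the correlation between the degrees of adjacent vertices.

\subsection{Results for Independent Entries}
Let $H^\circ=H+\Xi$, where $\Xi$ is diagonal and independent of $H$, with independent entries distributed as $h_{12}$. Let $s_{\rm sc}$ be the Stieltjes transform of the semicircle law. We use three known results.

\medskip\noindent
\textbf{(F1) The random edge} (\cite[Theorems 1.6, 1.7 and Section 2.2]{HY}, building on \cite{Lee}). For some fixed $\ell_0\ge3$ there is a random function
\[
K(w)=\frac1w+w+\sum_{\ell=1}^{\ell_0}b_{2\ell}\,w^{2\ell-1}
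\]
with the following properties. Each $b_{2\ell}$ is a linear combination, with bounded deterministic coefficients, of terms
\begin{equation}\label{eq:forest}
N^{-\nu}\sum\nolimits^*\prod_{e\in E(\mathcal T)}\bigl(h_e^{2j_e}-N^{-1}1\{j_e=1\}\bigr),
\end{equation}
where $\mathcal T$ is a forest with $\nu$ components and the integers $j_e\ge1$ sum to $\ell$. With overwhelming probability, the solution $\tilde s$ of $z=K(-\tilde s(z))$ close to $s_{\rm sc}$ is the Stieltjes transform of a symmetric probability measure $\tilde\rho$ supported on $[-\tilde L,\tilde L]$. Its density is positive inside the support and has square root behavior at the endpoints, and $K'(-\tilde s(z))=O(|z-\tilde L|^{1/2})$ near $\tilde L$. If $\tilde\rho[\gamma_a,\infty)=(a-\frac12)/N$, then
\begin{equation}\label{eq:rigid}
\lambda_a(H^\circ)-\gamma_a\prec N^{-2/3}\min(a,N+1-a)^{-1/3},\qquad 1\le a\le N.
\end{equation}
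Finally, $\bigl(N^{2/3}(\lambda_a(H^\circ)-\tilde L)\bigr)_{a\le r}\rightsquigarrow(\tau_a)_{a\le r}$.

\medskip\noindent
\textbf{(F2) Delocalization} (\cite[Theorem 1.4(ii) and Corollary 1.5]{HHW}). Uniformly in $u\in[0,1]$ and deterministic unit vectors $y$, all unit eigenvectors $v$ of $H+u\Xi$ satisfy $y^Tv\prec N^{-1/2}$. The entries of $(H-z)^{-1}-s_{\rm sc}(z)I$ are $O_\prec((N\im z)^{-1/3}+q^{-1/3})$, simultaneously for $|\re z|\le3$ and $N^{-3/4}\le\im z\le1$.

\medskip\noindent
\textbf{(F3) Large deviations} (\cite[Lemma 3.8]{EKYY1}). Let $h,h'$ be independent vectors, each with at most $N$ independent entries distributed as $h_{12}$. Let $y$ be a deterministic vector and $B$ a deterministic matrix. Put $\beta(B)=q^{-1}\max_{u\ne v}|B_{uv}|+N^{-1}(\sum_{u\ne v}|B_{uv}|^2)^{1/2}$. Then
\[
h^Ty\prec\max_u|y_u|,\qquad \sum_{u\ne v}h_uB_{uv}h_v\prec\beta(B),\qquad h^TBh'\prec q^{-2}\max_u|B_{uu}|+\beta(B).
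\]
In particular $x_i\prec1$, so that $D_i=d(1+O_\prec(q^{-1}))$.

\section{Limit Theorems: Fixed Edge Count and Fixed Degrees}
\label{sec:3}

The proofs rest on (1) a decomposition of the spectral edge according to the stages in which a graph can be sampled, and (2) a criterion under which a statistic keeps its limit law when the earlier stages are frozen.

One can sample $G(N,p)$ by choosing first $e(G)$, then $D$, and then the graph given $D$. The statistics $Y_1,Y_2,Y_3$ carry the leading fluctuations of these three stages. They are implicit in the corrections of \cite{Lee,HY}, and the next proposition computes their coefficients.

\begin{prop}\label{prop:edge}
There are deterministic $L_N=2+O(q^{-2})$ and $\alpha_N=O(1)$ such that the functions of the degree sequence
\[
T=L_N+\frac{Y_1}{q}+\frac{2Y_2}{q^2},\qquad T'=T+\frac{\alpha_NY_1+2Y_\star}{q^3}
\]
satisfy
\begin{equation}\label{eq:edge}
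\tilde L=T'+\frac{3Y_3}{q^3}+O_\prec\bigl(q^{-4}N^{-1/2}+N^{-1}\bigr).
\end{equation}
Moreover, $\max_a|\lambda_a(H)-\lambda_a(H^\circ)|\prec q/N$, and $\mu_a-\lambda_a(H)\prec q/N$ for fixed $a$.
\end{prop}

Here $L_N$ is the critical value of $w\mapsto\E K(w)$ near $w=1$. Each tree statistic is $O_\prec(N^{-1/2})$ by Lemma \ref{lem:moments}, and $q/N\le N^{-2/3-\varepsilon/2}$ by Condition \ref{cond}.

The criterion uses two local moves. Each raises the degrees of two vertices $i\ne j$ by one and preserves all other degrees. An \emph{addition} inserts a missing edge $ij$. A \emph{switching} takes an oriented edge $(k,l)$ with $k\notin N[i]$ and $l\notin N[j]$, which we call \emph{valid}, and replaces it by $ik$ and $jl$. For a function $Z$ of the graph, put
\begin{align*}
\mathcal AZ(G)&=\frac1{M-e(G)}\sum_{ij\notin G}\{Z(G+ij)-Z(G)\},\\
\mathcal S_{ij}Z(G)&=\frac1{2e(G)}\sum_{(k,l)\text{ valid}}\{Z(G-kl+ik+jl)-Z(G)\},
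\end{align*}
with empty averages equal to zero. For a vector $U$, let $(\Pi U)_i$ be the average of $U_v$ over the vertices $v$ with $D_v=D_i$. Call a random variable \emph{negligible} if its $L^2(\PP)$ norm is $o((Nd)^{-1/2})$. The words invariant and equivariant refer to relabeling of the vertices.

\begin{prop}\label{prop:cond}
Let $Z$ be a real invariant function of the graph. Suppose that the square of the largest change of $Z$ under one move from $G$ is negligible, and that $\mathcal AZ$ is negligible.

(a) Then $\E[e^{\mathrm iZ}\mid e(G)]-\E e^{\mathrm iZ}\to0$ in $L^2$. If $m=Mp$ is an integer, then also $\E[e^{\mathrm iZ}\mid e(G)=m]-\E e^{\mathrm iZ}\to0$.

(b) Suppose in addition that $d=o(N^{1/3})$, and that there are an invariant scalar $c(G)$ and an equivariant vector $U(G)$, both bounded by a power of $N$, for which $\mathcal S_{12}Z-c-U_1-U_2$ and $(\Pi U)_1$ are negligible. Then $\E[e^{\mathrm iZ}\mid D]-\E e^{\mathrm iZ}\to0$ in $L^2$.
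\end{prop}

All hypotheses refer to $G(N,p)$, so no local law for the conditioned graphs is needed. We apply the criterion to smoothed counts of eigenvalues near $T$. A single move changes such a count by $O_\prec(N^{-1/3}q^{-1})$, a bound that exceeds the allowed size by a factor $N^{1/6}$. Appendix \ref{app:C} recovers this factor by showing that, on average, the motion of the eigenvalues cancels that of $T$.

\subsection{Fixed Number of Edges}

\begin{thm}\label{thm:m}
Consider $G(N,m)$, and let $\mathcal N$ be standard normal and independent of $(\tau_a)$.

(i) If $d/N^{1/6}\to\infty$, then $\bigl(N^{2/3}(\mu_a-L_N)\bigr)_{a\le r}\rightsquigarrow(\tau_a)_{a\le r}$.

(ii) If $d/N^{1/6}\to\kappa\in(0,\infty)$, then $\bigl(N^{2/3}(\mu_a-L_N)\bigr)_{a\le r}\rightsquigarrow\bigl(\tau_a+2\sqrt2\,\kappa^{-1}\mathcal N\bigr)_{a\le r}$.

(iii) If $d/N^{1/6}\to0$, then $\bigl(d\sqrt N(\mu_a-L_N)\bigr)_{a\le r}\rightsquigarrow2\sqrt2\,(\mathcal N,\dots,\mathcal N)$.
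\end{thm}

Thus, between $N^{1/6}$ and $N^{1/3}$, the two Erd\H{o}s--R\'enyi models have different limit laws on different scales.

\subsection{Fixed Degree Sequence}
We say that a random vector converges \emph{given $D$} if its conditional law under $\PP$ converges weakly in probability. Equivalently, there are sets $\mathcal D_N$ with $\PP(D\in\mathcal D_N)\to1$ such that the convergence holds in $G(\delta^{(N)})$ for every choice of $\delta^{(N)}\in\mathcal D_N$. In that graph, $T$ and $T'$ are deterministic.

\begin{thm}\label{thm:deg}
Fix $c>0$.

(i) If $d\ge N^{1/9+c}$ and $d=o(N^{1/3})$, then $\bigl(N^{2/3}(\mu_a-T)\bigr)_{a\le r}\rightsquigarrow(\tau_a)_{a\le r}$ given $D$.

(ii) If $d\le N^{1/9-c}$, then $\bigl(d^{3/2}\sqrt N(\mu_a-T')\bigr)_{a\le r}\rightsquigarrow3\sqrt2\,(\mathcal N,\dots,\mathcal N)$ given $D$.
\end{thm}

By (ii), the exponent $1/9$ in (i) cannot be lowered with any centering that depends only on the degrees.

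\section{Application to the Randomly Rescaled Adjacency Matrix}
\label{sec:4}
When $p$ is unknown, it is natural to normalize by the observed average degree $\bar D=2e(G)/N$. Let $\hat A=A/\sqrt{\bar D}$ and $\hat L_N=qL_N/\sqrt{(N-1)p}$.

\begin{cor}\label{cor}
In $G(N,p)$, all three statements of Theorem \ref{thm:m} hold with $\mu_a-L_N$ replaced by $\lambda_{a+1}(\hat A)-\hat L_N$.
\end{cor}

He and Knowles \cite{HK} suggested a hierarchy of Gaussian corrections whose sizes decrease in powers of $d^{-1}$. The expansion \eqref{eq:edge} shows that the first three decrease in powers of $d^{-1/2}$. This is why the transition for $\hat A$ already occurs at $N^{1/6}$.

\section{Discussion}
\label{sec:5}
Fixing the edge count and then the degrees removes two Gaussian terms from the spectral edge, and leaves the Tracy--Widom component intact in the ranges above.

Some cases are not covered. For $G(\delta)$ we do not identify the law in the window $d=N^{1/9+o(1)}$, where we expect an independent sum as in Theorem \ref{thm:m}(ii). Theorem \ref{thm:deg} concerns typical degree sequences, and it does not give a test for membership in $\mathcal D_N$. Its restriction $d=o(N^{1/3})$ comes from the error in a switching argument. The upper bound in Condition \ref{cond} comes mainly from the removal of the diagonal in (F1). We do not expect a further transition beyond either bound. Subpolynomial degrees lie outside the scope of (F1) and (F2).

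\appendix

\section{Expansion of the Random Edge}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
\emph{Size of the coefficients.} Since $h_e$ takes two values, $h_e^{2j}=u_j/N+v_jh_e$ with $u_1=1$, $u_j=O(q^{2-2j})$ and $v_j=O(q^{1-2j})$. Each factor of \eqref{eq:forest} therefore has the form $u/N+vh_e$ with $u,v=O(q^{-j_e})$, and $u=0$ if $j_e=1$. Deleting an edge of a forest creates one more component. Expanding the product thus writes \eqref{eq:forest} as a linear combination of $1$ and statistics $Y_{\mathcal T'}$, with coefficients $O(q^{-\ell})$. By Lemma \ref{lem:moments},
\begin{equation}\label{eq:b}
\E b_2=0,\qquad \E b_{2\ell}=O(q^{-\ell}),\qquad b_{2\ell}-\E b_{2\ell}\prec q^{-\ell}N^{-1/2}.
\end{equation}

\emph{The first three coefficients.} Inverting $z=K(w)$ at infinity shows that the second, fourth and sixth moments of $\tilde\rho$ are
\[
1+b_2,\qquad b_4+2(1+b_2)^2,\qquad b_6+6b_4(1+b_2)+5(1+b_2)^3 .
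\]
By \eqref{eq:rigid}, they differ from $M_n=N^{-1}\tr(H^\circ)^n$, $n=2,4,6$, by $O_\prec(N^{-1})$. Up to this error,
\begin{equation}\label{eq:cum}
b_2=M_2-1,\qquad b_4=M_4-2M_2^2,\qquad b_6=M_6-6M_4M_2+7M_2^3 .
\end{equation}

Write $\approx$ for equality up to deterministic terms, deterministic multiples $O(q^{-3})$ of $Y_1$, and errors $O_\prec(q^{-4}N^{-1/2}+N^{-1})$. Expand $M_n$ over closed walks. Walks whose graph has a cycle or a loop contribute $O_\prec(N^{-1})$ by Lemma \ref{lem:moments}. Walks on trees that use some edge at least four times contribute $\approx0$, by the bounds on $u_j$ and $v_j$. The other walks use each edge twice and correspond to rooted plane trees. For $n=4$ these are two paths, and for $n=6$ they are two stars and three paths. By \eqref{eq:square}, the sum $N^{-1}\sum^*\prod h_e^2$ for a two-edge path, a three-edge star and a three-edge path is, respectively,
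\[
\approx\frac{2Y_1}q+\frac{Y_2}{q^2},\qquad \approx\frac{3Y_1}q+\frac{3Y_2}{q^2}+\frac{Y_\star}{q^3},\qquad \approx\frac{3Y_1}q+\frac{2Y_2}{q^2}+\frac{Y_3}{q^3}.
\]
Here we used $g-q^{-1}=O(q/N)$, and that disconnected forests contribute $O_\prec(N^{-1})$. Hence
\[
M_2\approx\frac{Y_1}q,\qquad M_4\approx\frac{4Y_1}q+\frac{2Y_2}{q^2},\qquad M_6\approx\frac{15Y_1}q+\frac{12Y_2}{q^2}+\frac{2Y_\star+3Y_3}{q^3}.
\]
We have $\E M_2=1$ and $\E M_4=2+O(q^{-2})$. Linearizing \eqref{eq:cum} gives $b_4\approx M_4-4M_2$ and $b_6\approx M_6-6M_4+9M_2$. Thus
\begin{equation}\label{eq:b246}
b_2\approx Y_1/q,\qquad b_4\approx2Y_2/q^2,\qquad b_6\approx(2Y_\star+3Y_3)/q^3 .
\end{equation}
Taking expectations identifies the omitted deterministic terms with $\E b_{2\ell}$, within the stated error.

\emph{The edge.} By (F1), $\tilde L$ is the value of $K$ at its critical point near $1$, which is nondegenerate. Let $\bar w=1+O(q^{-2})$ be the corresponding critical point of $\E K$, and let $L_N=\E K(\bar w)$. Taylor's theorem and \eqref{eq:b} give
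\[
\tilde L-L_N=\sum_\ell\bar w^{2\ell-1}(b_{2\ell}-\E b_{2\ell})+O_\prec(N^{-1}).
\]
Now \eqref{eq:edge} follows from \eqref{eq:b246} for $\ell\le3$ and \eqref{eq:b} for $\ell\ge4$.

\emph{The diagonal and the mean.} For almost every $u$, the derivative of $\lambda_a(H+u\Xi)$ is $v^T\Xi v$ for some unit eigenvector $v$. By (F2), this is $O_\prec(N^{-1}\sum_i|\Xi_{ii}|)=O_\prec(q/N)$. Integrating over $u$, using Minkowski's inequality in every $L^n$, proves the claim about $H^\circ$.

Next, $(A+pI)/q=H+fyy^T$ with $y=N^{-1/2}\one$ and $f=d/q\to\infty$. Interlacing gives $\mu_a+p/q\le\lambda_a(H)$. For the reverse bound (cf.\ \cite{HHW}), let $\sigma\prec N^{-1/2}$ be the norm of the projection of $y$ on the span of the top $a$ eigenvectors of $H$. For $v$ in that span and real $t$, the quadratic form of $H+fyy^T-\lambda_a(H)$ at $v+ty$ is, with overwhelming probability, at least
\[
f(t+y^Tv)^2-10\sigma|t|\,\|v\|-5t^2\ge-C\sigma^2\|v\|^2 .
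\]
We used $\|H-\lambda_a(H)\|\le5$ and $|t|\le|t+y^Tv|+\sigma\|v\|$. Since $\|v+ty\|^2\ge(1-\sigma^2)\|v\|^2$, the max--min principle gives $\mu_a+p/q\ge\lambda_a(H)-O_\prec(N^{-1})$. Finally, $p/q=O(q/N)$.
\end{proof}

\section{Conditioning}

\begin{proof}[Proof of Proposition \ref{prop:cond}]
Let $F=e^{\mathrm iZ}$. By Taylor's theorem, $\mathcal AF-\mathrm iF\mathcal AZ$ and $\mathcal S_{12}F-\mathrm iF\mathcal S_{12}Z$ are negligible.

(a) Put $F_n=\E[F\mid e(G)=n]$. Adding a uniform missing edge to $G(N,n)$ produces $G(N,n+1)$, so $F_{n+1}-F_n=\E[\mathcal AF\mid e(G)=n]$. In the window $|n-Mp|\le C\sqrt{Nd}$, the binomial probabilities $\PP(e(G)=n)$ are at least $c_C(Nd)^{-1/2}$. The oscillation of $F_n$ over the window is therefore at most $c_C^{-1}\sqrt{Nd}\,\E|\mathcal AF|=o(1)$. The window has probability at least $1-C^{-2}$, and $|F|=1$. Letting $C\to\infty$ proves (a).

(b) Put $f(\delta)=\E[F\mid D=\delta]$. By (a), it suffices to prove $\E\Var(f(D)\mid e(G))\to0$.

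Consider the chain on $n$-edge graphs that deletes a uniform edge and then adds a uniform missing edge. It is a lazy Bernoulli--Laplace chain, with spectral gap $M/(n(M-n+1))\ge1/n$ \cite{DS}. Hence, for any functions $\phi$ and $\psi$ of the graph,
\[
\Var(\phi\mid e(G)=n)\le\frac{n}{M-n+1}\,\E\Bigl[\sum_{ij\notin G}|\phi(G+ij)-\psi(G)|^2\Bigm|e(G)=n-1\Bigr].
\]
We also have $\frac{n}{M-n+1}\PP(e(G)=n)=\frac p{1-p}\PP(e(G)=n-1)$. Choose the invariant functions $\phi=f(D)$ and $\psi=f(D)+\E[\mathrm iFc\mid D]$. Averaging over $n$ and using symmetry yields
\begin{equation}\label{eq:poincare}
\E\Var(f(D)\mid e(G))\le Nd\;\E\Bigl[1\{A_{12}=0\}\bigl|f(D+e_1+e_2)-f(D)-\E[\mathrm iFc\mid D]\bigr|^2\Bigr],
\end{equation}
where $e_1,e_2$ are coordinate vectors.

Let $\delta$ have all entries in $[d/2,2d]$, as $D$ does with overwhelming probability. Suppose that $\delta$ and $\delta'=\delta+e_1+e_2$ are both graphical. We claim that
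\begin{equation}\label{eq:switch}
f(\delta')-f(\delta)=\E[\mathcal S_{12}F\mid D=\delta]+O(p).
\end{equation}
We use McKay's bound \cite{McK}: any $n\le3$ given edges all lie in $G(\delta')$ with probability $O(p^n)$. To recall its proof, condition on the presence of all but one of them, say $uv$. A graph containing $uv$ admits at least $Nd/2-O(d^2)$ replacements of $uv,kl$ by $uk,vl$ that keep the other given edges. A graph without $uv$ arises from $O(d^2)$ such replacements. So $uv$ has conditional probability $O(d/N)$.

Let $\Omega$ be the set of triples $(G,k,l)$ where $G$ has degrees $\delta$ and $(k,l)$ is an oriented edge. Let $\Omega'$ be the set of triples $(G',k,l)$ where $G'$ has degrees $\delta'$ and contains $1k$ and $2l$. The uniform measure on either set has a uniform graph as its marginal. Switching is a bijection from the valid triples of $\Omega$ to the triples of $\Omega'$ with $k\ne l$ and $kl\notin G'$. The excluded fraction of $\Omega$ is $O(d^2/(Nd))=O(p)$. An excluded triple of $\Omega'$ comes from a path of length three from $1$ to $2$, from such a path of length two, or from the edge $12$, which accounts for $O(d)$ triples. By McKay's bound, the excluded fraction of $\Omega'$ is $O(d^{-2}(N^2p^3+Np^2+dp))=O(p)$. Averaging $F$ on both sides of the bijection proves \eqref{eq:switch}.

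Permuting vertices of equal degree preserves $F$ and the law of $G$ given $D$. Therefore $\E[FU_i\mid D]=\E[F(\Pi U)_i\mid D]$, which is negligible. It follows that $\E[\mathcal S_{12}F-\mathrm iFc\mid D]$ is negligible. The right side of \eqref{eq:poincare} is thus $o(1)+O(Ndp^2)=o(1)$, since $d=o(N^{1/3})$.
\end{proof}

\section{Effect of Local Moves}
\label{app:C}

Write $E_{uv}=e_ue_v^T+e_ve_u^T$. A move replaces $H$ by $H+V$, where $V=E_{ij}/q$ for an addition and $V=(E_{ik}+E_{jl}-E_{kl})/q$ for a switching. We denote the resulting change of a statistic by $\Delta$. By \eqref{eq:Y12},
\begin{equation}\label{eq:DT}
\Delta Y_2=\frac{2(x_i+x_j)}{Nq}+\frac{4p}{Nq^2},\qquad N\Delta T=\frac2{q^2}+\frac{4(x_i+x_j)}{q^3}+O(q^{-4}).
\end{equation}
Angle brackets denote the average over all oriented edges $(k,l)$ of $G$. Since $D_k=d(1+O_\prec(q^{-1}))$, we have $\langle x_k\rangle=Y_1+O_\prec(q^{-1})\prec q^{-1}$. With overwhelming probability, a fraction $O(p)$ of the oriented edges is invalid, and a fraction $O(p)$ of the pairs $(i,j)$ admits no addition.

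\subsection{Resolvent estimates}
In this subsection and the next, $d\ge N^{1/9+c}$ for some $c>0$. Let $\chi_a=N^{2/3}(\lambda_a(H)-T)$. Proposition \ref{prop:edge} gives $T-\tilde L\prec N^{-2/3-c'}$ for some $c'>0$. By (F1),
\begin{equation}\label{eq:chi}
(\chi_a)_{a\le r}\rightsquigarrow(\tau_a)_{a\le r}\ \text{ under }\PP,\qquad \sum_a(1+\chi_a^2)^{-1}\prec1 .
\end{equation}
A diagonal argument provides a sequence $\omega\to\infty$ with $\omega=N^{o(1)}$ such that this sum is at most $\sqrt\omega$ with overwhelming probability. Define
\[
\mathcal Z=\{z:|z-T|\le\omega N^{-2/3},\ \eta:=\im z\ge\omega^{-1}N^{-2/3}\},\qquad \gamma=q^{-2}+N^{-1/6},
\]
and put $R=(H-z)^{-1}$, $W=\im R$ and $s=N^{-1}\tr R$.

\begin{lemma}\label{lem:res}
Simultaneously for $z\in\mathcal Z$, all vertices $u,v$, and $n=0,1,2$,
\begin{gather}
W_{uv}\prec N^{-1/3},\qquad (R^2)_{uv}\prec N^{1/3},\qquad (WH^n\one)_u\prec N^{1/6},\label{eq:W}\\
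R_{uv}=-(1+x_u/q)1\{u=v\}-h_{uv}+O_\prec(\gamma).\label{eq:R}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:chi}, $\sum_a|\lambda_a(H)-z|^{-2}\prec N^{4/3}$. Together with the spectral decomposition and (F2), applied to coordinate vectors and to $N^{-1/2}\one$, this gives \eqref{eq:W}.

Each $\lambda_a(H)$ is within $O_\prec(N^{-2/3})$ of every point of the $a$th quantile interval of $\tilde\rho$. The inverse distances of these points from $z$ are $O_\prec((N/a)^{2/3})$. Hence $s-\tilde s\prec N^{-5/3}\sum_a(N/a)^{4/3}\prec N^{-1/3}$. Also $K'(w)=1-w^{-2}+O_\prec(\gamma)$ near $w=1$ by \eqref{eq:b}, while $K'(-\tilde s)\prec N^{-1/3}$ by (F1). Thus $s=-1+O_\prec(\gamma)$. Clearly $z=2+O_\prec(\gamma)$.

Let $\Lambda=\max_{u,v}|(R+I)_{uv}|$. By (F2), $\Lambda=o(1)$ with overwhelming probability. By symmetry it suffices to treat the block $\Gamma=(R_{uv})_{u,v\le2}$. Let $\check H$ be the minor of $H$ on $\{3,\dots,N\}$, let $\check R=(\check H-z)^{-1}$, and let $h_u=(h_{uv})_{v\ge3}$ for $u=1,2$. Schur's formula reads
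\begin{equation}\label{eq:schur}
\Gamma^{-1}=h_{12}E_{12}-z-Q,\qquad Q_{uv}=h_u^T\check Rh_v .
\end{equation}
The identity $\check R_{vw}=R_{vw}-\sum_{a,b\le2}R_{va}(\Gamma^{-1})_{ab}R_{bw}$ and \eqref{eq:W} show that the entries of $\check R+I$ are $O(\Lambda)$, and that
\begin{equation}\label{eq:minor}
N^{-1}\tr\check R-s\prec N^{-2/3},\qquad \|\check R\|_{\rm HS}^2=\eta^{-1}\im\tr\check R\prec N^{4/3}.
\end{equation}
We apply (F3) given $\check H$. A net argument makes its bounds simultaneous in $z$. By \eqref{eq:square}, the diagonal part of the quadratic form $Q_{uu}$ is
\[
N^{-1}\tr\check R+g\sum_{v\ge3}h_{uv}\check R_{vv}=-1-x_u/q+O_\prec(\gamma+\Lambda/q).
\]
Its off-diagonal part and $Q_{12}$ are $O_\prec(\gamma+\Lambda/q)$. Inverting \eqref{eq:schur} gives \eqref{eq:R} with error $O_\prec(\gamma+\Lambda/q)$. This implies $\Lambda\prec q^{-1}+\gamma$, so the error is $O_\prec(\gamma)$.
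\end{proof}

The next lemma says that, after averaging over vertices of equal degree, the spectral weight of vertex $i$ at the edge is proportional to $1+3x_i/q$.

\begin{lemma}\label{lem:que}
Let $z=T+N^{-2/3}\zeta$, where $\zeta$ is deterministic, $|\zeta|\le C$ and $\im\zeta\ge1/\omega$. Put $U_i=q^{-2}\{W_{ii}-(1+3x_i/q)\im s\}$. Then $\|(\Pi U)_1\|_{L^2}\prec q^{-2}N^{-1/3}\gamma$, uniformly in $\zeta$.
\end{lemma}

\begin{proof}
Let $\xi_i=N^{1/3}\{W_{ii}/|R_{ii}|^2-(1+x_i/q)\im s\}\prec1$. By \eqref{eq:R}, $|R_{ii}|^2=1+2x_i/q+O_\prec(\gamma)$, so
\[
U_i=q^{-2}N^{-1/3}\{(1+2x_i/q)\xi_i+O_\prec(\gamma)\}.
\]
The number $x_i$ is constant on degree classes. By Lemma \ref{lem:class}, and since $p\le N^{-1/3}$, it suffices to show $\E_n\xi_1\xi_2\prec N^{-1/3}$ in the notation of that lemma. From here on we work under $\E_n$.

Define $\check z$ like $z$, but with the sums in $Y_1$ and $Y_2$ restricted to the vertices $\{3,\dots,N\}$. This changes $Y_1$ by $O_\prec(1/N)$ and $Y_2$ by $O_\prec(q/N)$, since $x_v\prec1$ and $\sum_v|h_{uv}|\prec q$. So $\check z$ is a function of $\check H$ and $z-\check z\prec1/N$. By \eqref{eq:W} and \eqref{eq:schur}, $\im Q_{uu}\prec N^{-1/3}$ on $\mathcal Z$. Hence
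\[
|\partial_zQ_{uv}|\le\eta^{-1}(\im Q_{uu}\im Q_{vv})^{1/2}\prec N^{1/3}.
\]
Replacing $z$ by $\check z$ therefore changes $Q$, and likewise $s$, by $O_\prec(N^{-2/3})$. From \eqref{eq:schur},
\[
\frac{W_{11}}{|R_{11}|^2}=-\im\frac1{R_{11}}=\eta+\im Q_{11}-\im\frac{(h_{12}-Q_{12})^2}{z+Q_{22}},
\]
where $z+Q_{22}=1+o(1)$ and $h_{12}=-p/q$. Also $\|h_u\|^2=1+x_u/q+O_\prec(q/N)$ by \eqref{eq:square}. With $\check W=\im\check R(\check z)$, these facts and \eqref{eq:minor} give, for $u=1,2$,
\begin{gather*}
\xi_u=\check\xi_u+O_\prec\bigl(N^{-1/3}+N^{1/3}|Q_{12}(\check z)|^2\bigr),\\
\check\xi_u=N^{1/3}\Bigl\{h_u^T\check Wh_u-\frac{\|h_u\|^2}{N-2}\tr\check W\Bigr\}\prec1 .
\end{gather*}

Under $\E_n$, the objects $\check H,h_1,h_2$ are independent. Each $h_u$ is a uniform permutation of a fixed vector whose norm and sum are $O_\prec(1)$. Therefore
\[
\E_nh_uh_u^T=\frac{\|h_u\|^2}{N-2}I+\beta(J-I),\qquad \beta\prec N^{-2},
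\]
and this matrix has norm $O_\prec(1/N)$. It follows from \eqref{eq:minor} that $\E_n|Q_{12}(\check z)|^2\prec N^{-2/3}$. By (F2) for the graph on $N-2$ vertices, $\one^T\check W\one\prec\tr\check W\prec N^{2/3}$. Thus $\E_n[\check\xi_u\mid\check H]=N^{1/3}\beta(\one^T\check W\one-\tr\check W)\prec1/N$. Since $\check\xi_1$ and $\check\xi_2$ are independent given $\check H$, we conclude that $\E_n\xi_1\xi_2\prec N^{-1/3}$.
\end{proof}

\subsection{Eigenvalue counts}
Let $\Phi$ be the linear space of smooth real functions $\varphi$ such that $\varphi'$ has compact support and $\varphi(-\infty)=0$. Let $P_b$ be the Cauchy density of scale $b$. Then
\[
2P_b(y)-P_{2b}(y)=\frac{6b^3}{\pi(y^2+b^2)(y^2+4b^2)}
\]
is a probability density. For $\varphi\in\Phi$, let $\varphi_\omega$ be the convolution of $\varphi$ with this density at $b=1/\omega$, and define $X_\varphi=\sum_a\varphi_\omega(\chi_a)$. We have $|\varphi_\omega(y)-\varphi(y)|\le C/(\omega(1+y^2))$. By the choice of $\omega$, with overwhelming probability,
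\begin{equation}\label{eq:smooth}
X_\varphi=\sum_a\varphi(\chi_a)+O(\omega^{-1/2}).
\end{equation}

\begin{lemma}\label{lem:X}
The function $X_\varphi$ satisfies the hypotheses of Proposition \ref{prop:cond}(a). If $d=o(N^{1/3})$, it also satisfies those of (b).
\end{lemma}

\begin{proof}
Let $\Theta(H,z)=\sum_a\{\pi+\arg(\lambda_a(H)-z)\}$, with arguments in $(-\pi,0)$, and let $\Theta_\zeta=\Theta(H,T+N^{-2/3}\zeta)$. Then
\[
X_\varphi=\frac1\pi\int\varphi'(y)\{2\Theta_{y+\mathrm i/\omega}-\Theta_{y+2\mathrm i/\omega}\}\,dy .
\]
By Minkowski's inequality, it suffices to verify the hypotheses for $\Theta_\zeta$, uniformly over the $\zeta$ that occur here. Put $z=T+N^{-2/3}\zeta$ and $\epsilon_N=q^{-2}N^{-1/3}\gamma$. Since $q\sqrt N\epsilon_N=N^{1/6}q^{-3}+q^{-1}$ decays polynomially, every $O_\prec(\epsilon_N)$ term is negligible. This is the source of the exponent $1/9$.

\emph{One move.} Let $z^*=z+\Delta T$. Let $\Gamma$ be the block of $R(z^*)$ on the two or four vertices involved, and regard $V$ as a matrix on those vertices. Since $\|V\Gamma\|\prec1/q$, integrating $\frac{d}{du}\log\det(H+uV-z^*)$ over $[0,1]$ gives
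\[
\Theta(H+V,z^*)-\Theta(H,z^*)=\im\tr\log(I+V\Gamma),
\]
with the logarithm defined by its power series. Expanding around $\re\Gamma$ and using \eqref{eq:W}, the right side equals
\[
\tr\{(I+V\re\Gamma)^{-1}V\im\Gamma\}+O_\prec(q^{-2}N^{-2/3}).
\]
By \eqref{eq:R}, $(I+V\re\Gamma)^{-1}V=t+O_\prec(q^{-2}\gamma)$, where
\[
t=V+V^2+V^3+V\{q^{-1}\diag(x)+H\}V .
\]
By \eqref{eq:DT} and the bound on $R^2$, the entries of $W(z^*)-W(z)$ are $O_\prec(q^{-2}N^{-2/3})$. For the same reason, $\Theta(H,z^*)-\Theta(H,z)=-N\Delta T\im s+O_\prec(q^{-4}N^{-2/3})$. With $W$ and $s$ evaluated at $z$, we obtain
\begin{equation}\label{eq:move}
\Delta\Theta_\zeta=\tr(tW)-q^{-2}\{2+4(x_i+x_j)/q\}\im s+O_\prec(\epsilon_N).
\end{equation}
In particular $\Delta\Theta_\zeta\prec N^{-1/3}/q$ for all moves, and the square of this bound is negligible. Including or omitting a fraction $O(p)$ of terms of this size changes an average by $O_\prec(N^{-2/3}/q)$, which is also negligible.

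\emph{Additions.} Up to $O(q^{-2}\gamma)$,
\[
t_{ij}=q^{-1}+q^{-3},\qquad t_{ii}=q^{-2}(1+x_j/q),\qquad t_{jj}=q^{-2}(1+x_i/q).
\]
Insert these in \eqref{eq:move} and average over all pairs $(i,j)$. The terms $2q^{-2}\im s$ cancel. The average of $W_{ij}$ is $O_\prec(N^{-5/6})$ by \eqref{eq:W}. The remaining terms are multiples of $q^{-3}Y_1\im s\prec q^{-3}N^{-5/6}$. Hence $\mathcal A\Theta_\zeta$ is negligible.

\emph{Switchings.} Take $(i,j)=(1,2)$. The event $A_{ij}=1$ contributes $O_\prec(\sqrt p\,N^{-1/3}/q)=O_\prec(N^{-5/6})$ in $L^2$, which is negligible. We also discard the fraction $O(p)$ of oriented edges with $l\in N[i]$ or $k\in N[j]$. Then $kl$ is the only edge among the four vertices, and the block of $H$ is $E_{kl}/q+O(p/q)$. Multiplying out gives, up to $O(q^{-2}\gamma)$,
\begin{gather*}
t_{ik}=t_{jl}=q^{-1}+q^{-3},\qquad t_{kl}=-q^{-1}-2q^{-3},\qquad t_{ij}=0,\\
t_{ii}=-t_{il}=q^{-2}+x_kq^{-3},\qquad t_{jj}=-t_{jk}=q^{-2}+x_lq^{-3},\\
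t_{kk}=2q^{-2}+(x_i+x_l)q^{-3},\qquad t_{ll}=2q^{-2}+(x_j+x_k)q^{-3}.
\end{gather*}
Insert these in \eqref{eq:move} and average over all oriented edges. Since $A=qH+p(J-I)$, the last bound in \eqref{eq:W} gives
\[
\langle W_{ik}\rangle=\langle W_{il}\rangle=\frac{(WA\one)_i}{2e(G)}\prec N^{-5/6},\qquad \langle x_kW_{il}\rangle=\frac{(WAH\one)_i}{2e(G)}\prec N^{-5/6},
\]
and likewise for $j$. Also $\langle x_k\rangle\prec q^{-1}$ and $\langle W_{kk}\rangle=\im s+O_\prec(N^{-1/3}/q)$. Define the invariant function
\[
c(G)=\bigl\langle-2(q^{-1}+2q^{-3})W_{kl}+2(2q^{-2}+x_lq^{-3})W_{kk}\bigr\rangle .
\]
Up to negligible terms,
\[
\mathcal S_{ij}\Theta_\zeta=c(G)+\sum_{u\in\{i,j\}}q^{-2}\Bigl\{W_{uu}+\frac{x_u}q\im s-\Bigl(1+\frac{4x_u}q\Bigr)\im s\Bigr\}=c(G)+U_i+U_j ,
\]
with $U$ as in Lemma \ref{lem:que}. That lemma shows that $(\Pi U)_1$ is negligible.
\end{proof}

\subsection{Tree statistics}
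We now assume only Condition \ref{cond}.

\begin{lemma}\label{lem:Y}
In $G(N,m)$, $\sqrt NY_2\rightsquigarrow\sqrt2\,\mathcal N$. If $d=o(N^{1/3})$, then $\sqrt NY_3\rightsquigarrow\sqrt2\,\mathcal N$ given $D$.
\end{lemma}

\begin{proof}
Both limits hold under $\PP$ by Lemma \ref{lem:moments}. By \eqref{eq:DT}, a move changes $\sqrt NY_2$ by $O_\prec((Nd)^{-1/2})$, and $\mathcal A(\sqrt NY_2)\prec(N^{-1/2}+p)(Nd)^{-1/2}$. So Proposition \ref{prop:cond}(a) applies to $\theta\sqrt NY_2$ for each real $\theta$, which proves the first claim.

For the second, let $Z=N^{-1/2}\{x^THx-2\,\one^Tx-g(N-1)\}$. Separate the walks in $x^THx=\one^TH^3\one$ according to their repeated vertices:
\[
x^THx=NY_3+2\sum\nolimits^*h_{uv}^2h_{vw}+\sum\nolimits^*h_{uv}^3+\sum\nolimits^*h_{uv}h_{vw}h_{wu}.
\]
By \eqref{eq:square} and Lemma \ref{lem:moments}, $Z=\sqrt NY_3+O_\prec(q^{-1})$. It remains to verify Proposition \ref{prop:cond}(b) for $\theta Z$.

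Let $\xi_i=(Hx)_i-1$. With $\check H,h_1,h_2$ as in \eqref{eq:schur}, (F3) gives
\[
\xi_1=h_1^T\check H\one+(\|h_1\|^2-1)+h_1^Th_2+h_{12}x_2=h_1^T\check H\one+O_\prec(q^{-1})\prec1,
\]
and similarly for $\xi_2$. Under $\E_n$ and given $\check H$, the two main terms are independent, with means $(\one^Th_u)(\one^T\check H\one)/(N-2)\prec N^{-1/2}$. Lemma \ref{lem:class} yields $\|(\Pi\xi)_1\|_{L^2}\to0$.

Both moves change $x$ by $(e_i+e_j)/q$, so
\[
\sqrt N\,\Delta Z=x^TVx+2(\xi_i+\xi_j)/q+O_\prec(q^{-2})\prec q^{-1}.
\]
For additions, the main terms have average $2Y_1^2/q+4(\|x\|^2/N-1)/q\prec N^{-1/2}/q$ over all pairs. For switchings, $\langle x^TVx\rangle=-2\langle x_kx_l\rangle/q+O_\prec(q^{-2})$. The hypotheses therefore hold for $Z$ with $c=-2\langle x_kx_l\rangle/(q\sqrt N)$ and $U=2\xi/(q\sqrt N)$.
\end{proof}

\section{Proofs of the Limit Theorems}

\begin{lemma}\label{lem:merge}
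Let $d\ge N^{1/9+c}$, and let $Y$ be either $0$ or $\sqrt NY_2$. Let $\QQ$ be $\PP$ conditioned on an event of probability at least $N^{-C}$. Suppose that
\[
\E_\QQ e^{\mathrm iX_\varphi+\mathrm i\theta Y}-\E e^{\mathrm iX_\varphi+\mathrm i\theta Y}\to0\qquad\text{for all }\varphi\in\Phi,\ \theta\in\mathbb R .
\]
If $(\chi_1,\dots,\chi_r,Y)$ converges in law under $\PP$, then it has the same limit under $\QQ$.
\end{lemma}

\begin{proof}
Take $\varphi_1,\dots,\varphi_r\in\Phi$ and put $S_b=\sum_a\varphi_b(\chi_a)$. The vector $(S_1,\dots,S_r,Y)$ is tight under $\PP$, by \eqref{eq:chi} and because $\tau_a\to-\infty$. By \eqref{eq:smooth}, the linearity of $\Phi$ and L\'evy's continuity theorem, along any subsequence on which it converges under $\PP$ it has the same limit under $\QQ$.

Given $y_1,\dots,y_r$ and $\upsilon>0$, choose $1_{(y_b+\upsilon,\infty)}\le\varphi_b\le1_{(y_b,\infty)}$. Then
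\[
\prod_b1\{\chi_b>y_b+\upsilon\}\le\prod_b\min\{1,(S_b-b+1)_+\}\le\prod_b1\{\chi_b>y_b\}.
\]
Multiply by a nonnegative bounded continuous function of $Y$, take expectations under both laws, and let $N\to\infty$ and then $\upsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deg}]
(i) By Lemma \ref{lem:X} and Proposition \ref{prop:cond}(b), $\E[e^{\mathrm iX_\varphi}\mid D]-\E e^{\mathrm iX_\varphi}\to0$ in $L^2$. Lemma \ref{lem:merge} with $Y=0$ shows that $\chi=(\chi_a)_{a\le r}$ converges to $\tau=(\tau_a)_{a\le r}$ conditionally on any sequence of $D$-measurable events with probabilities bounded away from zero. Let $\psi$ be bounded and continuous, and let $\upsilon>0$. Applying this along subsequences to the events $\{\pm(\E[\psi(\chi)\mid D]-\E\psi(\tau))>\upsilon\}$ shows that their probabilities tend to zero. Thus $\chi\rightsquigarrow\tau$ given $D$. Proposition \ref{prop:edge} lets us replace $\lambda_a(H)$ by $\mu_a$.

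(ii) Proposition \ref{prop:edge} and \eqref{eq:rigid} give
\begin{equation}\label{eq:gauss}
\mu_a=T'+3Y_3/q^3+O_\prec(q^{-4}N^{-1/2}+N^{-2/3}).
\end{equation}
For $d\le N^{1/9-c}$, the error is polynomially smaller than $q^{-3}N^{-1/2}$. Apply Lemma \ref{lem:Y}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:m}]
The law $\QQ$ of $G(N,m)$ is $\PP$ conditioned on an event of probability at least $1/N$ for large $N$. Under $\QQ$ we have $Y_1=0$, so
\begin{equation}\label{eq:sum}
\mu_a-L_N=2Y_2/q^2+(\mu_a-T),
\end{equation}
and $\sqrt NY_2\rightsquigarrow\sqrt2\,\mathcal N$ by Lemma \ref{lem:Y}. Passing to subsequences, we may treat two cases separately.

If $d\le N^{1/7}$, then \eqref{eq:gauss} gives $\mu_a-T\prec q^{-3}N^{-1/2}+N^{-2/3}$. This is polynomially smaller than $q^{-2}N^{-1/2}$, and (iii) follows.

If $d\ge N^{1/7}$, then Lemma \ref{lem:X}, Proposition \ref{prop:cond}(a) and Lemma \ref{lem:merge} show that $(N^{2/3}(\mu_a-T))_{a\le r}\rightsquigarrow\tau$ under $\QQ$. Comparing the two scales in \eqref{eq:sum} proves (i) and (iii). In case (ii), Theorem \ref{thm:deg}(i) applies. Since $Y_2$ is a function of $D$, the pair $(\chi,\sqrt NY_2)$ converges under $\PP$ to $(\tau,\sqrt2\,\mathcal N)$, with independent components. The hypotheses of Proposition \ref{prop:cond}(a) are preserved by linear combinations, so they hold for $X_\varphi+\theta\sqrt NY_2$. Lemma \ref{lem:merge} transfers the joint limit to $\QQ$, and (ii) follows from \eqref{eq:sum}.
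\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $\bar D=(N-1)p+qY_1$. With $c_N=q/\sqrt{(N-1)p}\to1$, this gives
\[
\lambda_{a+1}(\hat A)=c_N\,\mu_a\bigl\{1-Y_1/(2q)+O_\prec(N^{-1})\bigr\}.
\]
Since $\mu_a=2+O_\prec(q^{-2}+N^{-1/2})$, the term $Y_1/q$ in $T$ cancels:
\[
\lambda_{a+1}(\hat A)-\hat L_N=c_N\bigl\{2Y_2/q^2+(\mu_a-T)\bigr\}+O_\prec(q^{-3}N^{-1/2}+N^{-1}).
\]
The expression in braces is the right side of \eqref{eq:sum}. The bounds and limits used for it in the preceding proof also hold under $\PP$.
\end{proof}

\section{Auxiliary Results}

The first lemma is a standard moment computation (cf.\ \cite{J94}).

\begin{lemma}\label{lem:moments}
For a fixed forest $\mathcal T$ with $\nu$ components and no isolated vertices, $Y_{\mathcal T}\prec N^{-\nu/2}$. For a fixed connected graph with a cycle or a loop, and fixed exponents $n_e\ge1$, we have $\sum^*\prod_e(H^\circ_e)^{n_e}\prec1$. Under $\PP$, each of $\sqrt NY_2$ and $\sqrt NY_3$ converges in law to $\sqrt2\,\mathcal N$.
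\end{lemma}

\begin{proof}
Expand the $n$th moment of the unnormalized sum according to the way its $n$ labeled copies overlap. All moments of an entry are at most $1/N$ in absolute value. A union with $v$ vertices and $e$ edges therefore contributes $O(N^{v-e})$, and $v-e$ is at most the number of its components that are trees. In the second assertion there are no such components. In the first, a nonzero term covers each edge at least twice, so the union has at most $n\nu/2$ components. Markov's inequality proves both bounds.

For a path, the order $N^{n/2}$ is attained only when the copies coincide in vertex-disjoint pairs. A path has two automorphisms. Hence the $n$th moment of $\sqrt NY_2$ or $\sqrt NY_3$ tends to $(n-1)!!\,2^{n/2}$ for even $n$, and to $0$ for odd $n$.
\end{proof}

\begin{lemma}\label{lem:class}
Let $\xi$ be an equivariant real vector with $|\xi_i|\le N^C$ and $\xi_i\prec1$. Put $\pi_n=\PP(D_1=n)$, and let $\E_n$ denote expectation given $D_1=D_2=n$ and $A_{12}=0$. Suppose that $\E_n\xi_1\xi_2\prec b$, uniformly over the $n$ with $\pi_n\ge N^{-3}$. Then $\E(\Pi\xi)_1^2\prec b+p$.
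\end{lemma}

\begin{proof}
Let $N_n$ be the number of vertices of degree $n$, and let $S_n=\sum_i\xi_i1\{D_i=n\}$. With the convention $0/0=0$,
\[
\E(\Pi\xi)_1^2=N^{-1}\sum_n\E[S_n^2/N_n].
\]
The values with $\pi_n<N^{-3}$ contribute $O_\prec(N^{-2})$. The other values satisfy $n-d\prec q$, so there are at most $2d$ of them.

Fix such an $n$, and let $\beta_n$ be the binomial $(N-2,p)$ probability of $n$. Both $\beta_n$ and $\beta_{n-1}$ are $O(\pi_n)$. The event $D_1=D_2=n$ has probability $(1-p)\beta_n^2$ jointly with $A_{12}=0$, and $p\beta_{n-1}^2$ jointly with $A_{12}=1$. Therefore
\[
\E S_n^2\prec N\pi_n+N^2\pi_n^2(b+p),\qquad \Var N_n\le N\pi_n+N^2p(\beta_n-\beta_{n-1})^2 .
\]
On the event $N_n\ge N\pi_n/2$, the class contributes at most $2\E S_n^2/(N^2\pi_n)\prec N^{-1}+\pi_n(b+p)$. By Chebyshev's inequality, the complementary event has probability $O((N\pi_n)^{-1}+p)$. On that event $S_n^2/(NN_n)\le\pi_n\max_i\xi_i^2$, so it contributes $O_\prec(N^{-1}+p\pi_n)$. Summing over $n$ and using $d/N=p$ completes the proof.
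\end{proof}

\end{document}
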